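\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbf A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\begin{abstract}
Let $K$ be an imaginary quadratic field and let $p\geq5$ be any prime unramified in $K$. We show that Iwasawa's cyclotomic $\mu=0$ conjecture holds for a positive proportion of all the ray class characters of $K$ modulo $Mq$, where $M$ is fixed and $q$ runs through the large primes with $q\not\equiv1\pmod p$. This comes from a uniform theorem on $p$--ordinary newforms: if $f$ has level $q^2$ and character modulo $q$, then, under a standard hypothesis on its Galois image, a positive proportion of its twists modulo $Mq$ have vanishing $\mu$--invariant, with $M$ and the proportion depending only on $p$. The theorem also applies to mixed signature characters of real quadratic fields and to other odd, two--dimensional Artin representations.
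\end{abstract}

\title[Uniform vanishing of $\mu$--invariants]{Uniform Vanishing of Cyclotomic $\mu$--Invariants\\ and Applications to Ray Class Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $p\geq5$ be a prime and fix embeddings of $\overline\Q$ in $\mathbb C$ and $\overline\Q_p$. Let $H/F$ be a Galois extension of number fields, of group $G$ and of degree prime to $p$. Let $H_\infty$ be the cyclotomic $\Z_p$--extension of $H$ and $X$ its unramified Iwasawa module. For an irreducible representation $\rho$ of $G$, we write $\mu(\rho)$ for the $\mu$--invariant of the $\rho$--part of $X$. Iwasawa conjectured that $\mu(\rho)=0$. Ferrero and Washington \cite{FW} proved this when $H$ is abelian over $\Q$.

Equivariant Iwasawa theory either assumes this conjecture, as in \cite{GrP}, or works around it, as in \cite{JN} and \cite{GP}. For instance, Gambheera and Popescu \cite{GP} show that an equivariant $p$--adic $L$--function generates the Fitting ideal of the Iwasawa--Ritter--Weiss module, whether or not that function is divisible by $p$. In this paper we address the conjecture itself, for an arbitrary fixed $p\geq 5$, over quadratic base fields.

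Fix an integer $N\geq1$ prime to $p$. Call $q\geq1$ \emph{admissible} if $(q,Np)=1$ and $p\nmid\varphi(q)$. We say that a newform has \emph{modulus $q$} if its level divides $Nq^2$ and the conductor of its character divides $Nq$. We put
$$\kappa(m):=(\varphi(m)/m)^{128}.$$
This factor is bounded below when $m$ has a bounded number of prime divisors.

For a newform $f=\sum a_nq^n$, let $\rho_f$ be the $p$--adic representation in which the arithmetic Frobenius at $\ell$ has trace $a_\ell$. Let $\omega$ be the Teichm\"uller character. If $f$ is $p$--ordinary and $\bar\rho_f$ is irreducible, let $\mu(f,i)$ be the $\mu$--invariant of the dual Selmer group of $\rho_f\otimes\omega^i\otimes\Q_p/\Z_p$ over $\Q_\infty$. It is expected to vanish; for elliptic curves this is a conjecture of Greenberg \cite{Gr}. We will use the following hypothesis.
\begin{itemize}
\item[(H)] $\bar\rho_f$ is irreducible, and either $\bar\rho_f$ is unramified at $p$, or the image of $\rho_f$ contains $\SL_2(\Z_p)$ in some basis of a stable lattice.
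\end{itemize}
Our main result is the following.

\begin{theorem}\label{main}
There are an admissible integer $M$ and a constant $c>0$, depending only on $p$ and $N$, with the following property. Let $q$ be admissible, $m:=Mq$ and $i\in\Z$. Let $f$ be a $p$--ordinary newform of weight $3\leq k\leq p+1$ and modulus $q$, satisfying {\rm(H)}. Then
$$\#\{\chi\bmod m\mid\mu(f\otimes\chi,i)=0\}\geq c\,\kappa(m)\,\varphi(m).$$
\end{theorem}

The form $f$ may vary with $q$, and the twisting modulus may be as small as a constant times the square root of its level. All the twists $f\otimes\chi$ have modulus $m$. The theorem therefore reaches a positive proportion of whole families of forms, made up of many twist classes. As a first application, we treat the family of all ray class characters of an imaginary quadratic field.

\begin{theorem}\label{ray}
Let $K$ be an imaginary quadratic field of discriminant $-N$, with $p\nmid N$, and let $M$, $c$ be as above. Let $q$ be admissible and $m:=Mq$. Let $\Psi(m)$ be the group of ray class characters of $K$ modulo $m$, of order prime to $p$. Then
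$$\#\{\psi\in\Psi(m)\mid\mu(\psi)=0\}\geq cM^{-2}\kappa(m)\cdot\#\Psi(m).$$
\end{theorem}

Here $p$ may be split or inert in $K$, and may divide the class number. The second application includes the mixed signature characters of real quadratic fields, as well as representations which are not dihedral.

\begin{theorem}\label{artin}
Let $q$ be admissible and $m:=Mq$. Let $\rho$ be an odd, irreducible, two--dimensional Artin representation of $G_\Q$, whose image has order prime to $p$. Assume that the conductors of $\rho$ and $\det\rho$ divide $Nq^2$ and $Nq$, respectively. Then $\mu(\rho\otimes\chi)=0$ for at least $c\,\kappa(m)\varphi(m)$ characters $\chi$ modulo $m$.
\end{theorem}

These results fall short of Iwasawa's conjecture. They do not settle it for any prescribed character, and they do not apply to the totally odd characters of totally real fields studied in \cite{GP}.

\medskip
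{\bf Motivation and earlier work.} One branch of a $p$--adic $L$--function is a combination of the $p-1$ translates of a measure on $\Z_p^\times$ by roots of unity. To prove that $\mu=0$, one must exclude cancellation between these translates modulo $p$. Sinnott \cite{Si} did so for Dirichlet characters, where the measure comes from a rational function. Gillard \cite{Gi} and Schneps \cite{Sc} used elliptic functions in the same way for split prime towers, and Hida \cite{Hi} treated anticyclotomic towers. These arguments do not apply to the cyclotomic tower of a quadratic field, where the relevant measure is a modular symbol.

Kim and Sun \cite{KS} showed that modular symbol measures are non--zero modulo $p$, which gives $\mu=0$ on some unspecified branch. Lemma \ref{zoom} below is a form of their result, with a direct proof. Ash and Stevens \cite{AS} found infinitely many twisted $L$--values which are non--zero modulo $p$. Recently, Geng and Zhai \cite{GZ} proved Greenberg's conjecture for a fixed elliptic curve and all large $p$, and Pa\c sol and \c Turca\c s \cite{PT} obtained an averaged version for a fixed newform and large $p$. We work in the opposite range, where $p$ is fixed and the level grows.

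Our starting point is that the measure attached to a path between cusps $x$ and $y$ is a difference $m_x-m_y$. We show that if a single branch of this difference vanishes along each edge of a certain graph with $p^6$ edges, then all the branches vanish. A dimension count then shows that the branch cannot vanish for too many twists.

\medskip
The paper has the following structure. In \S2 we prove this rigidity statement. In \S3 we attach measures to modular symbols and determine when they vanish. In \S4 we prove Theorem \ref{main}, and in \S5 we deduce the two applications. The Appendix contains an estimate for conductors of twists.

\section{Algebraic Preliminaries}

\subsection{An Iwasawa algebra}
Put $s:=p-1$ and $[r]:=\mat r001$. Let $\cK_n$ be the principal congruence subgroup of level $p^n$ in ${\rm PGL}_2(\Z_p)$, and let $\Delta:=\{[\eta]\mid\eta^s=1\}$. The group $\cK_1$ is uniform, with generators
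$$u_+:=\mat1p01,\qquad u_-:=\mat10p1,\qquad t:=[1+p].$$
Let $\Lambda:=\F_p[[\cK_1]]$ and let $\fm$ be its maximal ideal. We have $g-1\in\fm^{p^{n-1}}$ for $g\in\cK_n$. Define
$$E_\pm:=-\sum_{\eta^s=1}\bar\eta^{-1}u_\pm^{\eta},\qquad E_0:=t-1.$$
Then $E_\pm\equiv u_\pm-1\bmod\fm^2$. By \cite[Theorem 7.24]{DDMS}, the graded ring of $\Lambda$ is the commutative polynomial ring on the classes of $E_+,E_-,E_0$. Conjugation by $[\eta]$ multiplies $E_\pm$ by $\bar\eta^{\pm1}$. In particular, $E_+^s$, $E_-^s$ and $E_0$ commute with $\Delta$.

The next lemma computes the leading term of a commutator. Such leading terms were used by Ardakov, Wei and Zhang \cite{AWZ} to study ideals in Iwasawa algebras.

\begin{lemma}\label{comm}
The element $Q:=E_+^sE_-^s-E_-^sE_+^s$ satisfies
$$Q\equiv2E_+^{s-1}E_-^{s-1}E_0^p\mod\fm^{3p-3}.$$
\end{lemma}
\begin{proof}
Since $\cK_1/\cK_2$ is abelian, $[\fm,\fm]\subseteq\fm^p$, and so $[\fm^2,\fm]\subseteq\fm^{p+1}$. We have
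$$u_+u_-u_+^{-1}u_-^{-1}=\mat{1+p^2+p^4}{-p^3}{p^3}{1-p^2}\equiv t^{2p}\mod\cK_3.$$
Hence $[E_+,E_-]\equiv2E_0^p\bmod\fm^{p+1}$. The Leibniz rule writes $Q$ as a sum of $s^2$ terms, each congruent to the right side in the statement, and $s^2\equiv1\bmod p$.
\end{proof}

\subsection{Measures modulo $p$}
Let $\F$ be a field of characteristic $p$, and let $\cM$ be the space of $\F$--valued measures on $\Z_p^\times$. The group $\Delta\cK_1$ acts on $\Z_p^\times$ by M\"obius transformations, and on $\cM$ by push--forward. On the disc $z+p\Z_p$, for $1\leq z\leq s$, we use the coordinate $y$ given by $x=z+py$. Let $\cM^n$ be the space of measures which kill $\binom yj$ on every disc, for all $j<n$. This filtration is separated and $\Delta$--stable. We write $\ord$ for its order function.

\begin{lemma}\label{order}
Each $\cM^n$ is $\Lambda$--stable and $\fm\cM^n\subseteq\cM^{n+1}$. Each of $E_+$, $E_-$ and $E_0$ raises the order of every non--zero measure by exactly $1$.
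\end{lemma}
\begin{proof}
Each $g\in\{u_+,u_-,t\}$ acts on the disc $z+p\Z_p$ by
$$gy=y+c_0+\sum_{j\geq1}c_jp^jy^j,\qquad c_j\in\Z_p,$$
where $c_0\equiv1,-z^2,z\bmod p$, respectively. Modulo $p$ we have
$$(1+Y)^{gy}=(1+Y)^{y+c_0}\prod_{j\geq1}(1+Y^{p^j})^{c_jy^j}.$$
For $r\geq1$, the coefficient of $Y^{rp^j}$ in the $j$--th factor is an integer valued polynomial in $y$ of degree at most $rj\leq rp^j-2$. Therefore $\binom{gy}n-\binom yn$ is congruent to $c_0\binom y{n-1}$ plus a combination of the $\binom yj$ with $j\leq n-2$. As $c_0$ is a unit on every disc, $g-1$ raises orders by exactly $1$. The lemma follows, because the three elements $g-1$ generate $\fm$ and are congruent to $E_+,E_-,E_0$ modulo $\fm^2$.
\end{proof}

\subsection{A rigidity theorem}
Let $e\in\F_p[\Delta]$ be the idempotent of a character of $\Delta$. Let $\mathcal X$ and $\mathcal Y$ be sets of representatives for the $\cK_4$--orbits on $\cK_1\cdot\infty$ and $\cK_1\cdot0$ in $\mathbb P^1(\Q_p)$. This means that $1/x$ and $y$ each run once through $p\Z_p/p^4\Z_p$. For $x\in\mathcal X$ and $y\in\mathcal Y$, choose $g_{xy}\in\Delta\cK_1$ sending $x$ to $\infty$ and $y$ to $0$. It is unique up to left multiplication by a diagonal matrix, and diagonal matrices commute with $e$.

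\begin{theorem}\label{rigid}
Let $(m_z)_{z\in\mathcal X\cup\mathcal Y}$ be a family in $\cM$ such that
$$e\,g_{xy}(m_x-m_y)=0\qquad\text{for all }x\in\mathcal X,\ y\in\mathcal Y.$$
Then all the $m_z$ are equal.
\end{theorem}
\begin{proof}
Extend $z\mapsto m_z$ to a function which is constant on $\cK_4$--orbits. After subtracting a fixed measure, we may assume that $m_\infty=0$. Suppose that the family is non--zero, and let $o$ be the least order of its members. We work in $V:=\cM^o/\cM^{o+p^3}$, with the filtration shifted so that $V=V^0$. The group $\cK_4$ acts trivially on $V$.

For $g\in\cK_1$, put $h_+(g):=g\,m_{g^{-1}\infty}$ and $h_-(g):=g\,m_{g^{-1}0}$. These functions factor through $\cK_1/\cK_4$, so they extend to continuous linear maps $h_\pm:\Lambda\to V$. The map $h_+$ commutes with left multiplication by upper triangular matrices, and $h_-$ with left multiplication by lower triangular matrices. Every coset of $\cK_4$ in $\cK_1$ contains a valid choice of some $g_{xy}$. So the hypothesis gives
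$$h:=eh_+=eh_-.$$
It follows that $h$ commutes with left multiplication by $E_+^s$, $E_-^s$ and $E_0$, and therefore by $Q$. Moreover,
\begin{equation}\label{zero}
h(E_+^r)=eE_+^rm_\infty=0\qquad\text{for all }r\geq0.
\end{equation}

We claim that $h$ takes a value of order at most $s-1$. Choose a sign and $g\in\cK_1$ such that $w:=h_\pm(g)$ has order $0$. For $0\leq r<s$ we have $eE_\pm^r=E_\pm^re_r$, where $e_r$ runs through all the primitive idempotents of $\F_p[\Delta]$. Some $e_rw$ has order $0$. By Lemma \ref{order}, $h(E_\pm^rg)=E_\pm^re_rw$ then has order $r$, which proves the claim.

The ideal $\fm^n$ is topologically spanned by the monomials
$$E_+^{sa'}E_-^{sb'}E_0^{c'}\cdot E_+^aE_-^b,\qquad0\leq a,b<s,$$
of degree at least $n$. Let $d$ be the minimum of $\ord h(E_+^aE_-^b)-a-b$ for $0\leq a,b<s$, and fix $(a,b)$ attaining it. Then
\begin{equation}\label{filt}
h(\fm^n)\subseteq V^{n+d}\qquad\text{for all }n\geq0,
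\end{equation}
where $V^j:=V$ for $j<0$. The claim shows that $d\leq s-1$.

Put $n:=b(3p-4)+a+b$. By Lemma \ref{comm},
$$Q^bE_+^aE_-^b\equiv(2E_-^sE_0^p)^b\,E_+^{a+b(s-1)}\mod\fm^{n+1}.$$
Apply $h$. By \eqref{zero} and \eqref{filt}, we obtain $Q^bh(E_+^aE_-^b)\in V^{n+d+1}$. On the other hand, Lemmas \ref{comm} and \ref{order} show that $Q$ raises orders in $\cM$ by exactly $3p-4$. Since
$$n+d\leq(p-2)(3p-1)<p^3,$$
the element $Q^bh(E_+^aE_-^b)$ has order exactly $n+d$ in $V$. This is a contradiction.
\end{proof}

\section{The Modular Symbol Modules}

\subsection{Definitions and Main Properties}
Let $f$ and $q$ be as in Theorem \ref{main}, and let $m$ be an admissible multiple of $q$. Let $\cO$ be the ring of integers of a finite extension of $\Q_p$ containing the $a_n$ and the $\varphi(m)$--th roots of unity. Let $\varpi$ be a uniformizer, $\F$ the residue field, and $\alpha\in\F^\times$ the class of $a_p$. We write $\A$ for the finite ad\`eles of $\Q$ away from $p$, and $\mathcal D$ for the group of degree zero divisors on $\mathbb P^1(\Q)$. We write $\{x,y\}\in\mathcal D$ for the divisor $(y)-(x)$.

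Let $\mathcal P$ be the module of polynomials over $\cO$ of degree at most $k-2$. A matrix $\gamma=\mat abcd$ acts by $(P|\gamma)(z):=(cz+d)^{k-2}P(\gamma z)$. Consider the functions
$$v:\mathcal D\times\GL_2(\A)\longrightarrow\mathcal P^\vee[1/p]$$
which are additive in the first variable, right invariant under an open subgroup, and satisfy
$$v(\gamma D,\gamma g)(P)=v(D,g)(P|\gamma)\qquad\text{for }\gamma\in\GL_2^+(\Z_{(p)}).$$
The group $\GL_2(\A)$ acts on them by right translation. This gives the usual Hecke operators $T_\ell$ for $\ell\neq p$. At $p$ we put
$$T_pv(D,g)(P):=\sum_\beta v(\beta^{-1}D,\beta^{-1}g)(P|\beta),$$
where $\beta$ runs through $\mat100p$ and the $\mat pj01$, $0\leq j<p$. By the Eichler--Shimura and Manin--Drinfeld theorems, this space contains a copy $\Pi$ of the representation of $\GL_2(\A)$ attached to $f$. The operator $T_p$ acts on $\Pi$ by $a_p$, and $T_\ell$ acts by $a_\ell$ on the vectors which are spherical at $\ell$. Let $\Pi_\cO$ be the $\GL_2(\A)$--stable lattice of $\mathcal P^\vee$--valued vectors.

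For $n$ prime to $Np$, let $\Pi_\cO(n)$ consist of the vectors fixed by all $g\in\prod_{\ell\neq p}\GL_2(\Z_\ell)$ with $g\equiv1\bmod n$ and $g\equiv\mat**01\bmod N$. It is a free $\cO$--module of finite rank. For $n\mid m$, the matrices $[a]$, $a\in\prod_{\ell\ne p}\Z_\ell^\times$, decompose it into eigenspaces $\Pi_\cO(n,\chi)$, indexed by the characters modulo $n$. This uses $p\nmid\varphi(n)$.

Let $n\in\{q,m\}$. Every twist $f\otimes\chi$, with $\chi$ modulo $n$, has modulus $n$ by \cite[Proposition 3.64]{Sh}. If $v\in\Pi_\cO(n,\chi)$, then $\xi:=([1/n]v)(\,\cdot\,,1)$ is a classical $\mathcal P^\vee$--valued modular symbol on $\Gamma_0(Nn^2)\cap\Gamma_1(Nn)$, belonging to $f\otimes\chi$. Let $N_\chi$ be the level of $f\otimes\chi$ and $\tau$ the divisor function. The theory of newforms \cite{Ca} gives
\begin{equation}\label{rank}
{\rm rank}\,\Pi_\cO(n,\chi)=\tau(Nn^2/N_\chi).
\end{equation}
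In particular, $\Pi_\cO(q)$ has rank at least $\varphi(q)$.

\subsection{The associated measures}
Let $I\subseteq\GL_2(\Z_p)$ be the group of matrices congruent to $\mat**01$ modulo $p$. We have $\GL_2(\Q_p)=\GL_2^+(\Q)I$, and $1|\gamma\equiv1\bmod p$ for $\gamma\in I$. Hence each $v\in\Pi_\cO$ defines a unique function
$$\bar v:\mathcal D\times\GL_2(\Q_p)\times\GL_2(\A)\longrightarrow\F,\qquad\bar v(D,1,g)=v(D,g)(1)\bmod\varpi,$$
which is invariant under $\GL_2^+(\Q)$ on the left and under $I$ on the right. Since $k-2\leq p-1$, the polynomials $1|\gamma$, $\gamma\in\SL_2(\Z)$, span $\mathcal P/\varpi$. So $\bar v=0$ only if $v\in\varpi\Pi_\cO$. We regard $\overline\Pi:=\Pi_\cO/\varpi$ as a space of such functions, and write $\overline\Pi(n)$ for the image of $\Pi_\cO(n)$. Rational matrices act on $\overline\Pi$ through $\GL_2(\A)$.

The centre of $\GL_2(\A)$ acts on $\overline\Pi$ by a character, and $\Q_p^\times=\Q^\times(1+p\Z_p)$. Therefore the centre of $\GL_2(\Q_p)$ acts by a character $\varepsilon$ which is trivial on $1+p\Z_p$. For $v\in\overline\Pi$ and $D\in\mathcal D$, put
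$$\nu_v(D)(z+p^n\Z_p):=\alpha^{-n}\,v\big(D,\mat{p^n}z01,1\big).$$
Since $1|\mat100p=p^{k-2}\equiv0$, the relation $T_p=a_p$ says that $\nu_v(D)$ is a measure on $\Q_p$. For $\gamma=\mat abcd\in\GL_2^+(\Q)$ and $j:=cz+d\neq0$, we have
$$\gamma\mat{p^n}z01=j\mat{p^n\gamma'(z)}{\gamma z}01\mat10{cp^n/j}1.$$
Consequently, for all sufficiently small balls $B$ containing $z$,
\begin{equation}\label{transf}
\nu_{\gamma v}(\gamma D)(\gamma B)=\alpha^{-\ord_p\gamma'(z)}\,\varepsilon(cz+d)^{-1}\,\nu_v(D)(B).
\end{equation}
We let $\Theta_v\in\cM$ be the restriction of $\nu_v\{0,\infty\}$ to $\Z_p^\times$.

\subsection{Degenerate vectors}

\begin{definition}
A vector $v\in\overline\Pi$ is degenerate if, for some cusps $x\neq y$, the measure $\nu_v\{x,y\}$ vanishes on a non--empty open subset of $\Q_p$.
\end{definition}

By \eqref{transf}, the set of degenerate vectors is stable under $\GL_2^+(\Q)$.

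\begin{lemma}\label{zoom}
If $v$ is degenerate, then $\nu_v\{r,\infty\}$ vanishes on $\Q_p\setminus\{r\}$, for every $r\in\Q$. In particular, the degenerate vectors form a subspace.
\end{lemma}
\begin{proof}
We first show that if $\nu_v\{y,\infty\}$ vanishes near a rational number $r\neq y$, then $\nu_v\{r,\infty\}$ vanishes away from $r$. After a translation, we may take $r=0$. For $P=p^n$, put
$$\sigma_1:=\mat P001,\qquad\sigma_2:=\mat P0{(P-1)/y}1.$$
The first matrix fixes $0$ and $\infty$, and the second fixes $0$ and $y$. Both are $n$--th powers of rational conjugates of $[p]$, which lies in a compact subgroup of $\GL_2(\A)$. So we can choose $n\geq1$ such that both fix $v$.

Near $0$, the measure $\nu:=\nu_v\{0,\infty\}$ equals $\nu_v\{0,y\}$. By \eqref{transf}, we get $\nu(\sigma_1B)=\alpha^{-n}\nu(B)=\nu(\sigma_2B)$ for all compact open sets $B$ near $0$. Thus $\nu$ is invariant near $0$ under $\sigma_1^{-1}\sigma_2$. In the coordinate $1/z$, this matrix is the translation by $b:=(P-1)/y\neq0$. For $j\geq0$, a coset of $p^jb\Z_p$ is the disjoint union of $p$ translates, by integer multiples of $b$, of a coset of $p^{j+1}b\Z_p$. Its measure is therefore $0$ in $\F$. So $\nu$ vanishes on a punctured neighbourhood of $0$. Applying \eqref{transf} to the powers of $\sigma_1$, we find that it vanishes on $\Q_p^\times$.

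Now suppose that some $\nu_v\{y,\infty\}$ vanishes on an open set. The first step gives the conclusion for one $r$, and a second application gives it for all $r$. In particular, every $\nu_v(D)$ has finite support. In general, this applies to some translate $\gamma v$. By \eqref{transf}, every $\nu_v(D)$ then has finite support, and we are back in the case just treated.
\end{proof}

\begin{proposition}\label{codim}
The subspace $A_0$ of degenerate vectors in $A:=\overline\Pi(q)$ has codimension at least $\varphi(q)/4$.
\end{proposition}
\begin{proof}
Since $\SL_2(\Q)$ is dense in $\SL_2(\A)$, degeneracy is preserved by every $g\in\GL_2(\A)$ whose determinant is a positive rational number. Write $\langle a\rangle$ for the action of $a\in(\Z/q)^\times$ on $A$ through the matrices $[a]$ with unit entries.

Let $\ell\nmid Npq$ be a prime with $\bar a_\ell\neq0$. The operator $T_\ell\langle\ell\rangle=\bar a_\ell\langle\ell\rangle$ is a sum of elements of $\GL_2(\A)$ of determinant $\ell$. So $\langle\ell\rangle$ preserves $A_0$. Let $J\subseteq(\Z/q)^\times$ be generated by these primes. A character $\chi$ trivial on $J$ satisfies $\bar\rho_f\otimes\bar\chi\cong\bar\rho_f$, so $\bar\chi$ occurs in ${\rm End}(\bar\rho_f)$. As $p\nmid\varphi(q)$, the index of $J$ is at most $4$. Therefore $A_1:=\bigcap_a\langle a\rangle A_0$ is an intersection of at most $4$ translates of $A_0$. Since $\dim A\geq\varphi(q)$, it suffices to prove that $A_1=0$.

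Let $v\in A_1$ and $\phi:=v(\,\cdot\,,1,1)$. This is an $\F$--valued modular symbol on $\Gamma:=\Gamma(q)\cap\Gamma_1(Np)$. If $\gamma\in\Gamma$, then $\gamma\infty\notin\Z_p$. By Lemma \ref{zoom},
$$\phi\{\gamma\infty,\infty\}=\nu_v\{\gamma\infty,\infty\}(\Z_p)=0.$$
Hence $r\mapsto\phi\{r,\infty\}$ is $\Gamma$--invariant, so $\phi$ is a boundary symbol. For $\ell\equiv1\bmod Npq$, the operator $T_\ell$ acts on boundary symbols by $1+\ell=2$. Some such $\ell$ has $\bar a_\ell\neq2$. Indeed, otherwise $\bar\rho_f$ would be trivial on $G_{\Q(\zeta_{Npq})}$, whereas it is odd and irreducible, hence absolutely irreducible. So $\phi=0$. The same holds for all the $\langle a\rangle v$, and strong approximation gives $v=0$.
\end{proof}

\section{A Uniform Vanishing Theorem for $\mu$--Invariants}

\subsection{The Iwasawa theoretic set up}
Fix $i$, and let $e$ be the idempotent of $\omega^{-i}$. Then $e\cM\cong\F[[1+p\Z_p]]$ is a power series ring in one variable. Let $g:=f\otimes\chi$, with $\chi$ of conductor prime to $Np$. Let $\xi$ be a $\mathcal P^\vee$--valued modular symbol on $\Gamma_1(L)$, with $p\nmid L$, on which the $T_\ell$, $\ell\nmid L$, act as on $g$. Define $\Theta_\xi\in\cM$ by
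$$\Theta_\xi(z+p^n\Z_p):=a_p(g)^{-n}\,\xi\{-z/p^n,\infty\}(1)\bmod\varpi\qquad(z\in\Z).$$
As $k>2$, the series $e\Theta_\xi$ is, up to sign, the reduction of the $\omega^i$--branch of the Mazur--Tate--Teitelbaum $p$--adic $L$--function \cite{MTT} of $\xi$. If $\xi$ comes from $v\in\Pi_\cO(m,\chi)$ as in \S3.1, then the definitions and \eqref{transf} give
\begin{equation}\label{compare}
\Theta_\xi=\Theta_{[1/m]\bar v}=[1/m]\,\Theta_{\bar v}.
\end{equation}

To pass to Selmer groups we need two known results. Let $T$ be a Galois stable lattice in the ordinary part of the parabolic cohomology of weight $k$, or in one of its Hecke eigenspaces. Let $T''$ be its quotient by the invariants of inertia at $p$. The comparison isomorphism identifies
$$\mathbf D(T):=\big(T''(k-1)\,\widehat\otimes\,\widehat\Z_p^{\rm ur}\big)^{G_{\Q_p}}$$
with a lattice of cusp forms. If $T$ has rank two and belongs to $g$, then \emph{Kato's periods} of $g$ are the periods of a generator of $\mathbf D(T)$ with respect to generators of $T^\pm$. Since $\bar\rho_g$ is irreducible, all such lattices are homothetic, and these periods are well defined up to units.

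\begin{theorem}[Kato, Ohta]\label{KO}\leavevmode
\begin{enumerate}
\item Assume that $T_g/(\sigma-1)T_g$ is free of rank one for some $\sigma\in G_{\Q(\zeta_{p^\infty})}$, where $T_g$ is a stable lattice in $\rho_g$. Then the dual Selmer group of $\rho_g\otimes\omega^i$ over $\Q_\infty$ is torsion. Its characteristic ideal contains the $\omega^i$--branch $L_p(g,i)$ of the $p$--adic $L$--function of $g$, normalized by Kato's periods.
\item If $\mathcal H$ is the ordinary part of $H^1_{\rm par}(\Gamma_1(L),\mathcal P^\vee)$, with $p\nmid L$ and $L\geq 5$, then the forms in $\mathbf D(\mathcal H)$ have $p$--integral $q$--expansions.
\end{enumerate}
\end{theorem}

Part (1) is \cite[Theorem 17.4]{Ka}. The large image hypothesis made there is used only through residual irreducibility and the existence of $\sigma$; see \cite[Theorem 13.4]{Ka} and \cite[\S2.5]{Sk}. Part (2) is the specialization to weight $k$ of Ohta's integral Eichler--Shimura isomorphism \cite{Oh}. Its agreement with the comparison isomorphism is proved in \cite[\S\S7.4 and 9]{KLZ}.

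The element $\sigma$ exists under (H). If the image of $\rho_f$ contains the perfect group $\SL_2(\Z_p)$, take $\sigma\in G_{\Q^{\rm ab}}$ acting by $\mat1101$. If $\bar\rho_f$ is unramified at $p$, multiply complex conjugation by an element of inertia at $p$ with cyclotomic character $-1$. The product fixes $\Q(\zeta_{p^\infty})$ and has eigenvalues $1,-1$ on $\bar\rho_g$. Its prime--to--$p$ part has eigenvalues $1,-1$ on $T_g$, and serves as $\sigma$.

\begin{proposition}\label{criterion}
If $e\Theta_\xi\neq0$ for some symbol $\xi$ as above, then $\mu(g,i)=0$.
\end{proposition}
\begin{proof}
We may assume that $L\geq5$. Let $\ell\mid L$. Let $V_\ell$ be the operator on symbols which corresponds to $g(z)\mapsto g(\ell z)$. It preserves integrality, and $\Theta_{V_\ell\xi'}=\ell^{-1}[\ell]^{-1}\Theta_{\xi'}$. The series $e\Theta_{\xi'}$, for $\xi'\in\cO[U_\ell]\xi$, form a non--zero, finite dimensional $\F$--space. This space is not stable under $[\ell]$, which acts on $e\cM$ as multiplication by a non--constant power series. Hence, for some $\xi'$, the symbol $\xi'':=\xi'-V_\ell U_\ell\xi'$ has $e\Theta_{\xi''}\neq0$. It is killed by $U_\ell$.

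Repeating this for each $\ell\mid L$, and raising $L$ without changing its prime factors, we may assume that $\xi$ is killed by all these $U_\ell$. The symbols with this property are spanned by the two symbols of the eigenform $g^\flat:=\sum_{(n,L)=1}a_n(g)q^n$. Choose periods $\Omega^\pm$ which make these two symbols integral and non--zero modulo $\varpi$. Then the $\omega^i$--branch $L^\flat$ of the $p$--adic $L$--function of $g^\flat$, normalized by $\Omega^\pm$, is non--zero modulo $\varpi$.

Let $T\subseteq\mathcal H$ be the eigenlattice of $g^\flat$. Since $\bar\rho_g$ is irreducible, boundary cohomology plays no role, and the two normalized symbols generate $T^\pm$. By Theorem \ref{KO}(2), $\mathbf D(T)\subseteq\mathbf D(\mathcal H)$ is generated by $b\,g^\flat$, with $b$ a $p$--adic integer. So Kato's periods are $b\,\Omega^\pm$. It follows that $L^\flat$ is the product of $L_p(g,i)$, of $b$, and of the integral Euler factors at the primes dividing $L$. By Theorem \ref{KO}(1), $L^\flat$ lies in the characteristic ideal, and so $\mu(g,i)=0$.
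\end{proof}

\subsection{The auxiliary modulus}
We now realize the graph of Theorem \ref{rigid} by rational cusps. The determinants of its edges must be admissible.

\begin{lemma}\label{primes}
There are sets of integers $\mathcal A$ and $\mathcal B$, representing $(-1+p\Z)/p^4\Z$ and $p\Z/p^4\Z$, such that $a-Nb$ is a prime larger than $N$ for all $a\in\mathcal A$ and $b\in\mathcal B$.
\end{lemma}
\begin{proof}
Write each unknown as its prescribed residue plus $p^4$ times a free variable. The $p^6$ affine forms $a-Nb$ have complexity at most one in the sense of \cite{GT}. Indeed, given one of them, the others split into those not involving its $a$, and the rest, which do not involve its $b$. All the forms are $\equiv-1\bmod p$. Modulo any other prime, they all equal $1$ if every $a$ is $1$ and every $b$ is $0$. Their linear parts are positive on an open cone. Green and Tao \cite[Corollaries 1.7 and 1.9]{GT} prove that a system of complexity at most two, with no such local obstruction, takes arbitrarily large simultaneous prime values.
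\end{proof}

Let $M$ be the least common multiple of these primes. They are $\equiv-1\bmod p$, so $M$ is admissible. It depends only on $p$ and $N$. For $a\in\mathcal A$ and $b\in\mathcal B$, put
$$\delta_{ab}:=\begin{pmatrix}a&b\\N(a+1)&Nb+1\end{pmatrix}.$$
This matrix has determinant $a-Nb$. It is congruent to $\mat**01$ modulo $N$, and to $[-1]$ modulo $p$. The cusps
$$x_a:=\delta_{ab}\infty=\frac a{N(a+1)},\qquad y_b:=\delta_{ab}0=\frac b{Nb+1}$$
form sets $\mathcal X$ and $\mathcal Y$ as in \S2.3, and we may take $g_{x_ay_b}=\delta_{ab}^{-1}$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $m=Mq$. Each $\delta_{ab}^{-1}$ maps $\overline\Pi(q)$ into $\overline\Pi(m)$. Consider the linear map
$$\Phi:\overline\Pi(q)\longrightarrow\bigoplus_{a,b}e\cM,\qquad v\longmapsto\big(e\Theta_{\delta_{ab}^{-1}v}\big)_{a,b}.$$
Let $v\in\ker\Phi$, and let $m_z$ be the restriction of $\nu_v\{\infty,z\}$ to $\Z_p^\times$. For $\gamma=\delta_{ab}$, the factor in \eqref{transf} equals $1$ on $\Z_p^\times$. Therefore
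$$e\,\delta_{ab}^{-1}(m_{x_a}-m_{y_b})=e\Theta_{\delta_{ab}^{-1}v}=0.$$
By Theorem \ref{rigid}, $\nu_v\{y_b,x_a\}$ vanishes on $\Z_p^\times$, so $v$ is degenerate. By Proposition \ref{codim}, $\Phi$ has rank at least $\varphi(q)/4$. Since $\Phi$ has $p^6$ components, the map $v\mapsto e\Theta_v$ has rank at least $\varphi(q)/(4p^6)$ on $\overline\Pi(m)$.

Let $\mathcal G$ be the set of $\chi$ modulo $m$ with $\mu(f\otimes\chi,i)=0$. By \eqref{compare} and Proposition \ref{criterion}, the map $v\mapsto e\Theta_v$ kills the $\chi$--eigenspace whenever $\chi\notin\mathcal G$. By \eqref{rank},
$$\sum_{\chi\in\mathcal G}\tau(Nm^2/N_\chi)\geq\frac{\varphi(q)}{4p^6}\geq\frac{\varphi(m)}{4p^6M}.$$
The Cauchy--Schwarz inequality and Lemma \ref{moment} now give $\#\mathcal G\geq c\,\kappa(m)\varphi(m)$, with $c:=(4p^6M\tau(N))^{-2}$.
\end{proof}

\section{On Iwasawa's Conjecture for Ray Class Fields}

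\begin{proof}[Proof of Theorem \ref{artin}]
The representation $\rho$ comes from a newform $\theta$ of weight one and modulus $q$. This is due to Hecke in the dihedral case, and to Khare and Wintenberger \cite{KW} in general. Let $\epsilon$ be the character of $\theta$. Multiply $\theta$ by the level one Eisenstein series of weight $p-1$ which is congruent to $1$ modulo $p$. The result is a form of weight $p$ and character $\epsilon$, congruent to $\theta$.

Modulo $p$, the operator $T_p$ in weight $p$ acts on $q$--expansions as $U_p$. The $q$--expansion of $\theta$ is killed by $U_p^2-a_p(\theta)U_p+\epsilon(p)$, and both roots of this polynomial are units. The lifting lemma \cite[Lemme 6.11]{DS} therefore gives a $p$--ordinary newform $f$ of weight $p$ and modulus $q$, with $\bar\rho_f\cong\bar\rho$. The representation $\bar\rho$ is irreducible, because the image of $\rho$ has order prime to $p$. It is also unramified at $p$. So (H) holds. By Theorem \ref{main}, it remains to prove that $\mu(f\otimes\chi,0)=0$ implies $\mu(\rho\otimes\chi)=0$.

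Let $H/\Q$ be the extension cut out by $\rho\otimes\chi$. Its group $G$ has order prime to $p$. Let $W$ be the space of $\bar\rho\otimes\bar\chi$ over a finite field. By inflation--restriction, ${\rm Hom}_G(X,W)$ is the group of everywhere unramified classes in $H^1(\Q_\infty,W)$. Such a class is locally trivial at every place not above $p$, since the absolute Galois group of the residue field has order prime to $p$. Above $p$, the group of unramified local classes is finite. So the everywhere locally trivial classes have finite index in ${\rm Hom}_G(X,W)$.

Since $H^0(\Q_\infty,W)=0$, these classes inject into the $\varpi$--torsion of the Selmer group of $f\otimes\chi$. This torsion is finite when $\mu(f\otimes\chi,0)=0$. Hence the $\rho\otimes\chi$--part of $X/pX$ is finite, which means that $\mu(\rho\otimes\chi)=0$.
\end{proof}

If $\psi$ is a character of a quadratic field $K$, of order prime to $p$, and ${\rm Ind}\,\psi$ is irreducible, then Shapiro's lemma shows that $\mu(\psi)=0$ if and only if $\mu({\rm Ind}\,\psi)=0$. The representation ${\rm Ind}\,\psi$ is odd if $K$ is imaginary, or if $K$ is real and $\psi$ has mixed signature.

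\begin{proof}[Proof of Theorem \ref{ray}]
Let $C\subseteq\Psi(m)$ be the group of characters $\chi\circ N_{K/\Q}$, with $\chi$ modulo $m$. Let $\psi\in\Psi(q)$. If $\psi$ is invariant under ${\rm Gal}(K/\Q)$, then every character in $\psi C$ cuts out an abelian extension of $\Q$, and has $\mu=0$ by \cite{FW}. Otherwise, ${\rm Ind}\,\psi$ is odd and irreducible. Its conductor divides $Nq^2$, and that of its determinant divides $Nq$. So Theorem \ref{artin} applies to it.

In both cases, a proportion at least $c\,\kappa(m)$ of the coset $\psi C$ has $\mu=0$, with the same $c$ for all $\psi$. These cosets partition the subgroup $\Psi(q)C$. Its index in $\Psi(m)$ is at most $M^2$, because the kernel of $Cl_K(m)\to Cl_K(q)$ has order at most $M^2$.
\end{proof}

\appendix
\section{Conductor Computations}

We keep the notations of \S3.1.

\begin{lemma}\label{moment}
We have
$$\sum_{\chi\bmod m}\tau(Nm^2/N_\chi)^2\leq\tau(N)^2\,\varphi(m)\,\kappa(m)^{-1}.$$
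\end{lemma}
\begin{proof}
Choose $\chi$ uniformly at random. Its components $\chi_\ell$ at the primes $\ell\mid m$ are independent. Let $\ell^n$ exactly divide $m$, let $\pi$ be the local representation of $f$ at $\ell$, and write $\mathfrak a(\cdot)$ for conductor exponents. The prime $\ell$ contributes to $\tau(Nm^2/N_\chi)$ the factor $2n-\mathfrak a(\pi\otimes\chi_\ell)+1$. This is at most $2J+1$, where
$$J:=n-\lfloor\mathfrak a(\pi\otimes\chi_\ell)/2\rfloor.$$

If $\pi$ is the principal series attached to $\chi_1,\chi_2$, then $\mathfrak a(\pi\otimes\chi_\ell)=\mathfrak a(\chi_1\chi_\ell)+\mathfrak a(\chi_2\chi_\ell)$. Otherwise, write $\pi=\pi_0\otimes\chi_1$, with $\pi_0$ of minimal conductor among its twists. Then $\mathfrak a(\pi\otimes\chi_\ell)=\max(\mathfrak a(\pi_0),2\mathfrak a(\chi_1\chi_\ell))$, by \cite[Proposition 3.4]{Tu}. In either case, $J\geq r$ forces $\mathfrak a(\chi_j\chi_\ell)\leq n-r$ for one of at most two characters $\chi_j$. For $1\leq r\leq n$, this has probability at most $2\varphi(\ell^{n-r})/\varphi(\ell^n)\leq4\ell^{-r}$. The mean of $(2J+1)^2$ is therefore at most
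$$1+\sum_{r\geq1}8r\cdot4\ell^{-r}\leq1+\frac{128}\ell\leq\Big(1-\frac1\ell\Big)^{-128}.$$
The primes dividing $N$ contribute at most $\tau(N)^2$. Taking the product over $\ell\mid m$ proves the lemma.
\end{proof}

\end{document}
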